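\documentclass[11pt,a4paper]{article}
\usepackage[T1]{fontenc}
\usepackage[utf8]{inputenc}
\usepackage[english]{babel}
\usepackage[margin=27mm]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathtools}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue,urlcolor=blue]{hyperref}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}

\newcommand{\Sp}{\mathrm{Sp}}
\newcommand{\Sph}{\mathbb S}
\newcommand{\Fp}{\mathbb F_p}
\newcommand{\ZZ}{\mathbb Z}
\newcommand{\TT}{\mathbb T}
\newcommand{\Ff}{\mathcal F}
\newcommand{\Pp}{\mathcal P}
\newcommand{\tE}{\widetilde E}
\newcommand{\Res}{\operatorname{Res}}
\newcommand{\infl}{\operatorname{inf}}
\newcommand{\map}{\operatorname{map}}
\newcommand{\Map}{\operatorname{Map}}
\newcommand{\Hom}{\operatorname{Hom}}
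\newcommand{\Ext}{\operatorname{Ext}}
\newcommand{\THH}{\operatorname{THH}}
\newcommand{\id}{\mathrm{id}}
\newcommand{\NormG}{N_e^G}

\title{The generalized Segal conjecture via wreath products}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We give a short proof of the generalized Segal conjecture, recently
established by Nikolaus: up to completion at the augmentation ideal of the
Burnside ring, the norm of any bounded-below spectrum is Borel-complete.
No case of the conjecture is assumed. We replace a $p$-group by its
Frattini quotient and then lower the rank by means of a wreath product.
For $C_p$ we identify the obstruction with a topological Hochschild
cohomology spectrum, which vanishes for reasons of depth. In particular we
reprove the theorems of Carlsson and of Bergsaker and Rognes, with no use of
the Adams spectral sequence or the Singer construction.
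\end{abstract}

\tableofcontents

\section{Introduction}

Carlsson's solution of the Segal conjecture~\cite{Car} compares the fixed
points and the homotopy fixed points of the equivariant sphere. Nikolaus
conjectured in \cite[Conjecture~7.10 and Remark~7.11]{NikICM}, and proved
in~\cite{Nik}, that the sphere can be replaced by the
Hill--Hopkins--Ravenel norm $\NormG X$ of any bounded-below spectrum $X$.
In this paper we give a direct proof of both forms of his result.

\begin{thm}\label{thm:tate}
Let $G\ne e$ be a finite $p$-group and let $X$ be a bounded-below spectrum.
Then the proper Tate diagonal
$\Delta_G\colon X\to(X^{\otimes G})^{\varphi G}$ is a $p$-completion.
\end{thm}

\begin{thm}\label{thm:main}
Let $G$ be a finite group, $I(G)$ the augmentation ideal of its Burnside
ring $A(G)$, and $X$ a bounded-below spectrum. Then
$(\NormG X)^\wedge_{I(G)}$ is Borel-complete, and hence
\[
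 \bigl((\NormG X)^G\bigr)^\wedge_{I(G)}\simeq(X^{\otimes G})^{hG}.
\]
\end{thm}

As in \cite{Car,BR,Nik}, we deduce these from a vanishing statement. Let
$\Pp$ be the family of proper subgroups of $G$ and put
\[
 D_G(X)=F(\tE\Pp,\NormG X)^G .
\]
In the terminology of \cite{Nik}, this is the \emph{isotropy defect} of the
norm.

\begin{thm}\label{thm:vanishing}
If $G\ne e$ is a finite $p$-group and $X$ is bounded below, then
$D_G(X)/p=0$.
\end{thm}

The proof is an induction on the order of $G$, for all $X$ at once, and has
three cases.
\begin{enumerate}
\item If $G$ is not elementary abelian, its Frattini subgroup $J$ is
non-trivial, and we show that $D_G(X)\simeq D_{G/J}(X)$
(Section~\ref{sec:frattini}).
\item If $G=C_p$, we show for an $\Fp$-vector space $V$ that $D_G(V)$ is a
shift of the spectrum of $\Fp\otimes\Fp$-linear maps from $\Fp$ to a free
module. This is zero because the dual Steenrod algebra has infinite depth
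(Section~\ref{sec:cyclic}).
\item If $G=C_p\times K$ is elementary abelian and $K\ne e$, we apply the
theorem for $K$ to the three spectra $X$, $X^{\otimes p}$ and
$(X^{\otimes p})_{hC_p}$. Isotropy separation for the wreath product
$C_p\wr K$ then gives the theorem for $G$ (Section~\ref{sec:wreath}).
\end{enumerate}
Besides the formalism of equivariant spectra, we use three classical
results. The first is Quillen's nilpotence theorem in group cohomology.
The other two are B\"okstedt's computation of $\THH(\Fp)$, with its
standard consequences, and Milnor's description of the dual Steenrod algebra
as a ring. These two enter only in Section~\ref{sec:cyclic}, which a reader
who grants the case $G=C_p$ \cite[Theorem~III.1.7]{NS} can skip.

\subsection*{Previously known proofs}

For $G=C_p$ the theorems are due to Lin and Gunawardena \cite{Lin,Gun} when
$X=\Sph$, to Lun\o e-Nielsen and Rognes \cite{LNR} when $X$ has finite type,
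and to Nikolaus and Scholze \cite{NS} in general. Bergsaker and
Rognes~\cite{BR} treated all finite groups under finite type hypotheses.

The proof in \cite{Nik} is a formal reduction to their theorem for $X=\Fp$.
That theorem in turn rests on Carlsson's theorem, on the analysis of the
singular part through the Tits building \cite{Car,CMP}, and on an inverse
limit of Adams spectral sequences. It also needs the algebraic results of
Adams--Gunawardena--Miller \cite{AGM} and Priddy--Wilkerson \cite{PW} on
iterated Singer constructions. The argument below replaces this whole chain,
and so supplies the independent proof for $X=\Fp$ that is left open in the
introduction of \cite{Nik}. Two further proofs, by Subramanian and by Yang,
are reported there. We have not seen them and cannot compare them with ours.

Several of our ideas come from these sources. The use of nilpotent Euler
classes in case~(1) is Carlsson's \cite[\S III]{Car}. Postnikov towers are
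used in a similar way in the Tate orbit lemma \cite[Lemma~I.2.1]{NS} and by
Subramanian \cite[\S3.2]{Sub}. In case~(2) we start from the same input as
Nikolaus's short proof for $C_p$ \cite{NikCp}, and we use the same linear
relation between B\"okstedt classes. Hochschild cohomology takes the place of
his descent spectral sequence. The algebraic ancestor of case~(3) is the
method of \cite{AGM,PW}, also used in \cite[\S4]{BR}. There one identifies the
invariants of a Weyl $p$-group in localized cohomology by means of iterated
wreath products, and recovers the whole module by unipotence. We carry out an
argument of this kind on the defect itself, so that no cohomology and no
boundary map has to be computed. Finally, Lemma~\ref{lem:exact} and
Section~\ref{sec:reduction} are variants of formal steps in
\cite{MM,NS,Nik}, for which we give proofs.

\subsection*{Notation}

All groups are finite, except for the circle $\TT$. A $G$-spectrum is always
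genuine, and $F(-,-)$ is the internal mapping object. We identify abelian
groups with their Eilenberg--MacLane spectra and suppress $\Sigma^\infty$.
A $G$-spectrum is bounded below if all its geometric fixed points are.
For a family $\Ff$ of subgroups, $\tE\Ff$ is the cofiber of $E\Ff_+\to S^0$.
The Borel completion of $Y$ is $Y^h=F(EG_+,Y)$, and $\Delta_G$ is obtained by
applying $\Phi^G$ to $\NormG X\to(\NormG X)^h$.

We use the standard properties of the norms $N_H^G$, see \cite{HHR} and
\cite[\S9.2]{BH}. They are symmetric monoidal, preserve sifted colimits and
bounded-below objects, and are given on pointed spaces by indexed smash
products. They are transitive, commute with inflation, and satisfy the double
coset formula. For $H\le G$ and $J$ normal in $G$ one has
\begin{equation}\label{eq:norm}
 \Res^G_H\NormG X\simeq N_e^H(X^{\otimes[G:H]}),\qquad
 \Phi^J\NormG X\simeq N_e^{G/J}X,
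\end{equation}
the latter as $G/J$-spectra \cite[Proposition~2.1]{BR}.

\section{The isotropy defect}\label{sec:defect}

We will need the defect at every subgroup, together with its Weyl group
action. For $H\le G$ let $W_H=N_G(H)/H$, and let $\Ff[H]$ be the family of
subgroups of $N_G(H)$ which do not contain $H$.

\begin{defn}
For a $G$-spectrum $Y$, the geometric fixed points and the \emph{isotropy
defect} at $H$ are the spectra with $W_H$-action
\[
 \Phi^HY=(\tE\Ff[H]\otimes Y)^H,\qquad \Psi^HY=F(\tE\Ff[H],Y)^H .
\]
\end{defn}

Thus $D_G(X)=\Psi^G\NormG X$. The underlying spectrum of $\Psi^HY$ depends
only on $\Res^G_HY$. The functor $\Psi^H$ preserves limits. Since induction
equals coinduction, $\Psi^G$ kills spectra induced from proper subgroups.

If $Y$ is a module over a commutative algebra $R$ in $G$-spectra, then
$F(\tE\Ff[H],Y)$ is a module over $\tE\Ff[H]\otimes R$, because $\tE\Ff[H]$ is
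an idempotent algebra. Therefore
\begin{equation}\label{eq:module}
 \Psi^HY\text{ is a $\Phi^HR$-module in spectra with $W_H$-action.}
\end{equation}

\begin{lemma}\label{lem:filtration}
Let $Y$ be a $G$-spectrum and $\Ff$ a family of subgroups.
\begin{enumerate}
\item[(a)] $Y^G$ has a natural finite filtration with one layer
$(\Phi^HY)_{hW_H}$ for each conjugacy class of subgroups $H$.
\item[(b)] $F(\tE\Ff,Y)^G$ has a natural finite filtration with one layer
$(\Psi^HY)^{hW_H}$ for each conjugacy class of subgroups $H\notin\Ff$.
\item[(c)] If $\Psi^HY=0$ for all $H\ne e$, then $Y$ is Borel-complete.
\end{enumerate}
\end{lemma}

\begin{proof}
Suppose that a family $\Ff''$ is obtained from a family $\Ff'$ by adding the
conjugacy class of $H$. The cofiber of $E\Ff'_+\to E\Ff''_+$ is
\[
 E(H)=G_+\wedge_{N_G(H)}\bigl((EW_H)_+\wedge\tE\Ff[H]\bigr),
\]
since both have fixed points $S^0$ at the conjugates of $H$ and contractible
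fixed points elsewhere. The Wirthm\"uller and Adams isomorphisms give
$(E(H)\otimes Y)^G\simeq(\Phi^HY)_{hW_H}$, and adjunction gives
$F(E(H),Y)^G\simeq(\Psi^HY)^{hW_H}$. Now add one conjugacy class at a time,
starting from the empty family for (a) and from $\Ff$ for (b). For (c), apply
(b) to the trivial family in every subgroup of $G$. This shows that the fiber
of $Y\to Y^h$ is zero.
\end{proof}

For $R=\Sph$ and $P=\Sph_G$ the next lemma is \cite[Lemmas~4.1 and~4.2]{Nik}.
The extra generality is only used in Section~\ref{sec:cyclic}.

\begin{lemma}\label{lem:exact}
Let $R$ be a connective $\mathbb E_\infty$-ring and $P$ a connective
$\NormG R$-module. The functor
$D(M)=\Psi^G(\NormG M\otimes_{\NormG R}P)$ on $R$-modules is exact, and
$D(M)\simeq\lim_nD(\tau_{\le n}M)$ if $M$ is bounded below.
\end{lemma}

\begin{proof}
A cofiber sequence $M'\to M\to M''$ gives a finite filtration of $\NormG M$
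by $\NormG R$-modules \cite[\S A.3.4]{HHR}. Its $j$-th layer is the indexed
sum of the $(M'')^{\otimes S}\otimes(M')^{\otimes(G\setminus S)}$ over the
subsets $S\subseteq G$ with $j$ elements. For $0<j<|G|$ no such subset is
fixed by $G$. These layers are therefore sums of modules induced from proper
subgroups. They remain so after tensoring with $P$, and are then killed by
$\Psi^G$. The two remaining layers are $\NormG M'$ and $\NormG M''$, which
proves exactness.

For $H\le G$ of index $d$ we have
$\Phi^H(\NormG M\otimes_{\NormG R}P)\simeq
M^{\otimes d}\otimes_{R^{\otimes d}}\Phi^HP$.
If $M$ is $(-c)$-connective with $c\ge0$, then the map induced on this
spectrum by $M\to\tau_{\le n}M$ has $(n-c|G|)$-connective fiber. By
Lemma~\ref{lem:filtration}(a) the same holds on all fixed points. So the tower
converges already in $G$-spectra, and $\Psi^G$ preserves its limit.
\end{proof}

\begin{cor}\label{cor:vector}
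If $D_G(V)=0$ for all $\Fp$-vector spaces $V$, then $D_G(X)/p=0$ for all
bounded-below spectra $X$.
\end{cor}

\begin{proof}
By exactness, $D_G(X)/p\simeq D_G(X/p)$. Each homotopy group of $X/p$ is an
extension of two $\Fp$-vector spaces. Hence $D_G$ vanishes on every
$\tau_{\le n}(X/p)$, and so on $X/p$.
\end{proof}

\section{Reduction to the defect}\label{sec:reduction}

\begin{prop}\label{prop:reduction}
Theorem~\ref{thm:vanishing} implies Theorems~\ref{thm:tate}
and~\ref{thm:main}.
\end{prop}

\begin{proof}
Put $Y=\NormG X$. By \eqref{eq:norm} we have
$\Psi^HY\simeq D_H(X^{\otimes[G:H]})$. So $p$ acts invertibly on $\Psi^HY$
whenever $H\le G$ is a non-trivial $p$-group.

We begin with Theorem~\ref{thm:main}. Choose generators $a_1,\dots,a_r$ of
$I(G)$, so that $Y^\wedge_{I(G)}$ is the limit of the iterated cofibers
$Y_n=Y/(a_1^n,\dots,a_r^n)$. Let $H\ne e$. By \eqref{eq:module}, an element
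$a\in A(G)$ acts on $\Psi^H$ of any $G$-spectrum through its mark
$|a^H|\in\ZZ$. Choose $a\in I(G)$ whose mark $d\ge0$ generates the image of
$I(G)$ in $\ZZ$.

If $q$ is a prime such that $H$ is not a $q$-group, and $S$ is a Sylow
$q$-subgroup of $G$, then $[G:S]-[G/S]\in I(G)$ has mark $[G:S]$. Thus
$q\nmid d$. It follows that either $d=1$, or $H$ is a $p$-group and $d$ is a
power of $p$. In both cases $a$ acts invertibly on $\Psi^HY$, and hence on
$\Psi^HY_n$. But $a$ acts nilpotently on $Y_n$, so $\Psi^HY_n=0$. By
Lemma~\ref{lem:filtration}(c) each $Y_n$ is Borel-complete, and so is the
limit. Since the $a_i$ restrict to zero at the trivial group,
$Y\to Y^\wedge_{I(G)}$ is an underlying equivalence. Therefore
$Y^\wedge_{I(G)}\simeq Y^h$, and we take fixed points.

Now let $G\ne e$ be a $p$-group. By Lemma~\ref{lem:filtration}(c), $Y/p$ is
Borel-complete. Hence $Y\to Y^h$ and $\Delta_G$ are equivalences mod~$p$, and
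it remains to show that $\Phi^G(Y^h)$ is $p$-complete. The fiber $Q$ of
$Y^h\to(Y^h)^\wedge_p\simeq Y^\wedge_p$ is Borel-complete, and $p$ is
invertible on it. The class $[G/e]\in A(G)$ acts as $|G|$ on the underlying
spectrum, so it is invertible on $Q$. It acts as zero on $\Phi^GQ$. Thus
$\Phi^GQ=0$ and $\Phi^G(Y^h)\simeq\Phi^G(Y^\wedge_p)$.

All fixed points of $Y^\wedge_p$ are bounded below and $p$-complete. This
class of spectra is closed under homotopy orbits by a finite group $W$,
because $BW$ has finite skeleta. By Lemma~\ref{lem:filtration}(a) and
induction on $|H|$, it contains every $\Phi^H(Y^\wedge_p)$.
\end{proof}

\section{The Frattini quotient}\label{sec:frattini}

Let $\rho$ be the reduced complex regular representation of $G$. Then
$\rho^H\ne0$ exactly when $H\ne G$. Hence $\tE\Pp=S^{\infty\rho}$ and
\begin{equation}\label{eq:tower}
 \Psi^GY\simeq\lim_n\,(S^{-n\rho}\otimes Y)^G .
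\end{equation}
For a normal subgroup $J$ we have
$(S^{-n\rho}\otimes\tE\Ff[J]\otimes Y)^G\simeq
(S^{-n\rho^J}\otimes\Phi^JY)^{G/J}$, and $\rho^J$ is the reduced regular
representation of $G/J$. In the limit we obtain a cofiber sequence
\begin{equation}\label{eq:quotient}
 \Psi^G(E\Ff[J]_+\otimes Y)\longrightarrow\Psi^GY
 \longrightarrow\Psi^{G/J}(\Phi^JY).
\end{equation}

The Frattini subgroup of a $p$-group is the smallest normal subgroup with
elementary abelian quotient. We use Quillen's theorem that a class in
$H^*(W;\Fp)$ is nilpotent if it restricts to zero on every elementary abelian
$p$-subgroup of the finite group $W$. A short proof is given in \cite{QV}.

\begin{prop}\label{prop:frattini}
Let $G$ be a $p$-group with Frattini subgroup $J$, and let $Y$ be a
bounded-below $G$-spectrum. Then $\Psi^GY\simeq\Psi^{G/J}(\Phi^JY)$. In
particular $D_G(X)\simeq D_{G/J}(X)$ for bounded-below $X$.
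\end{prop}

\begin{proof}
We show that the first term of \eqref{eq:quotient} vanishes. By
\eqref{eq:tower} and Lemma~\ref{lem:filtration}(a), it suffices to prove that
\begin{equation}\label{eq:layer}
 \lim_n\,(S^{-n\rho^H}\otimes M)_{hW_H}=0
\end{equation}
for every $H\not\supseteq J$ and every bounded-below spectrum $M$ with
$W_H$-action.

Let $\chi\in H^*(W_H;\ZZ)$ be the Euler class of $\rho^H$. It has positive
degree. If $E/H\le W_H$ is elementary abelian, then $E\ne G$, as $H$ does not
contain $J$. So $\rho^E\ne0$, and $\chi$ restricts to zero on $E/H$. By
Quillen's theorem some power of $\chi$ is divisible by $p$. Since $|W_H|$
annihilates cohomology in positive degrees, $\chi$ is nilpotent.

If $M$ has a single homotopy group, the Thom isomorphism identifies the maps
of the tower in \eqref{eq:layer}, on homotopy groups, with cap product by
$\chi$ in group homology. The limit is then zero. By exactness,
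\eqref{eq:layer} holds for all bounded $M$. For general $M$ and fixed $n$, the
spectrum $(S^{-n\rho^H}\otimes M)_{hW_H}$ is the limit over $m$ of the
$(S^{-n\rho^H}\otimes\tau_{\le m}M)_{hW_H}$, because homotopy orbits preserve
connectivity. Exchanging the two limits proves \eqref{eq:layer}. The last
assertion follows from \eqref{eq:norm}.
\end{proof}

\section{The cyclic group of prime order}\label{sec:cyclic}

In this section we write $C=C_p$, $N=N_e^C$ and
\[
 k=\Fp,\qquad R=k\otimes k,\qquad B=k\otimes_Rk=\THH(k).
\]
We use the following computation of B\"okstedt and Hesselholt--Madsen
\cite{HM}, see \cite[Corollaries~IV.4.8 and~IV.4.13]{NS}.

\begin{thm}\label{thm:bokstedt}
We have $\pi_*B=k[u]$ with $|u|=2$, and $\pi_*B^{tC}=k[x^{\pm1}]$, where $x$ is
the image of $u$ under the cyclotomic Frobenius $\varphi\colon B\to B^{tC}$.
The class $u$ lifts to a class $\tilde u\in\pi_2B^{hC}$ which is killed by the
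canonical map $B^{hC}\to B^{tC}$.
\end{thm}

No case of Theorem~\ref{thm:tate} is involved here. Indeed, B\"okstedt's
theorem gives $\pi_*B^{h\TT}=\ZZ_p[\tilde u,t]/(\tilde ut-p)$,
$\pi_*B^{t\TT}=\ZZ_p[t^{\pm1}]$ and $\pi_*B^{tC}=k[t^{\pm1}]$. The ring map
$\varphi^{h\TT}\colon B^{h\TT}\to B^{t\TT}$ sends $t$ to a multiple of $p$,
because $\pi_{-2}B=0$, and so it sends $\tilde u$ to a unit.

We interpolate between $B$ and the norm by allowing coefficients, as in
Lindenstrauss--McCarthy \cite{LM}. Let $\sigma$ be a generator of $C$, and make
$Nk$ an algebra over $NR=Nk\otimes Nk$ by means of $(\id,\sigma)$. For an
$R$-module $M$ put
\[
 U(M)=NM\otimes_{NR}Nk,\qquad T(M)=U(M)^{tC},\qquad D(M)=\Psi^CU(M).
\]
Then $\Phi^CU(M)\simeq M\otimes_Rk$. Since $D(M)$ is the fiber of
$U(M)^C\to U(M)^{hC}$, the Tate square gives a natural fiber sequence
\[
 D(M)\longrightarrow M\otimes_Rk\xrightarrow{\ \varphi_M\ }T(M).
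\]
All three functors are exact by Lemma~\ref{lem:exact}, and $\varphi$ is a
transformation of lax symmetric monoidal functors. We need two examples.
\begin{itemize}
\item The Hochschild complex which computes $U(k)$ is the $p$-fold edgewise
subdivision of the cyclic bar construction of $k$. So $U(k)$ is $B$ with its
usual $C$-action, and $\varphi_k$ is the cyclotomic Frobenius, see
\cite{ABGHLM} and \cite[\S III.2]{NS}. Thus $\pi_*D(k)$ has as a basis the
boundaries $\partial x^{-n-1}$ for $n\ge0$, in degrees $-2n-3$.
\item For a $k$-vector space $V$, consider the free $R$-module $V\otimes k$.
Its norm is $NV\otimes_{Nk}NR$, so that $U(V\otimes k)\simeq NV$ and
$D(V\otimes k)\simeq D_C(V)$.
\end{itemize}
By the Yoneda lemma for exact functors, $\partial x^{-1}\in\pi_{-3}D(k)$
determines a natural map
\[
 \theta_M\colon\Sigma^{-3}\map_R(k,M)\longrightarrow D(M),
 \qquad f\longmapsto D(f)(\partial x^{-1}).
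\]
Its source is a shift of the topological Hochschild cohomology of $k$ with
coefficients in $M$.

\begin{prop}\label{prop:hochschild}
The map $\theta_M$ is an equivalence for every bounded-below $R$-module $M$.
\end{prop}

\begin{proof}
First let $M=k$. The homotopy of $\map_R(k,k)\simeq\map_k(B,k)$ is $k$ in each
degree $-2n\le0$ and zero otherwise. So it suffices to find $R$-linear maps
$d_n\colon k\to\Sigma^{2n}k$ with $T(d_n)(x^{-1})=x^{-n-1}$. Let
$\eta_1,\eta_2\colon k\to B$ be the inclusions of the two factors, which are
maps of $R$-algebras. View $B$ as a $k$-module through $\eta_1$, and let
$q_n\colon B\to\Sigma^{2n}k$ be the $k$-linear map which takes the coefficient
of $u^n$. We claim that $d_n=q_n\eta_2$ works.

For $i<j$ let $u_{ij}\in\pi_2(k\otimes_Rk\otimes_Rk)$ be the image of $u$ under
the inclusion of the factors $i$ and $j$. This group has basis
$u_{12},u_{23}$. Multiplying the first two factors, and then the last two, one
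finds $u_{13}=u_{12}+u_{23}$. By naturality the units
$x_i=T(\eta_i)(x)$ of $\pi_*T(B)$ satisfy $x_i=\varphi_B(u_{i3})$. The $B$-linear
map $u\colon\Sigma^2B\to B$ induces a $T(B)$-linear map $T(u)$, which sends $1$
to $\varphi_B(u_{12})=x_1-x_2$. Hence
\[
 x_1x_2^{-1}=1+T(u)(x_2^{-1})\qquad\text{in }\pi_0T(B).
\]
Apply the $T(k)$-linear map $T(q_n)$ to this equation, and put
$y_n=T(q_n)(x_2^{-1})=T(d_n)(x^{-1})$. Since $q_0\eta_1=\id$ and $q_0u=0$, we
get $xy_0=1$. For $n\ge1$ we have $q_n\eta_1=0$ and $q_nu=q_{n-1}$, and we get
$xy_n=y_{n-1}$. Thus $y_n=x^{-n-1}$, as claimed.

Next let $M=\bigoplus_Ik$. We check that both sides of $\theta$ preserve this
sum. This is clear for $M\otimes_Rk$, and it holds for
$\map_R(k,M)\simeq\map_k(B,M)$ because $B$ has finite type. It remains to show
that the cofiber $Q$ of $\bigoplus_IT(k)\to T(M)$ is zero. As a spectrum with
$C$-action, $U(M)$ is $B\otimes(I^p)_+$, and $B/\tilde u\simeq k$. Modulo
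$\tilde u$, our map is therefore the map
$\bigoplus_Ik^{tC}\to k[I^p]^{tC}$ induced by the diagonal $I\to I^p$. This is
an equivalence, since Tate cohomology commutes with sums of modules and $C$
acts freely off the diagonal. So $\tilde u$ acts invertibly on $Q$. But $Q$ is
a module over $T(k)=B^{tC}$, where $\tilde u$ is zero. Hence $Q=0$.

Since $\pi_0R=k$, this covers all discrete $R$-modules. Both sides of $\theta$
are exact and preserve the limit of the Postnikov tower of a bounded-below
module, by Lemma~\ref{lem:exact}. The general case follows.
\end{proof}

\begin{cor}\label{cor:cyclic}
We have $D_{C_p}(V)=0$ for every $\Fp$-vector space $V$.
\end{cor}

\begin{proof}
We have to show that $\map_R(k,V\otimes k)=0$. The $\pi_*R$-module
$P=\pi_*(V\otimes k)$ is free. By \cite{Mil}, $\pi_*R$ is a polynomial algebra
on classes $\xi_1,\xi_2,\dots$ of positive degree, tensored with an exterior
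algebra if $p$ is odd. The $\xi_i$ act as zero on $k$ and form a regular
sequence on $P$. The long exact sequences for $\xi_1,\dots,\xi_s$ therefore
exhibit $\Ext^s_{\pi_*R}(k,P)$, up to a shift of grading, as a quotient of
$\Hom_{\pi_*R}(k,P/(\xi_1,\dots,\xi_s))$. This group is zero, because
$\xi_{s+1}$ acts injectively on the target. So the conditionally convergent
spectral sequence
\[
 \Ext^{*,*}_{\pi_*R}(k,P)\Longrightarrow\pi_*\map_R(k,V\otimes k)
\]
of \cite[Theorem~IV.4.1]{EKMM} has trivial $E_2$-page. Its abutment vanishes by
\cite[Theorem~7.1]{Boa}.
\end{proof}

\section{Wreath products and the vanishing of the defect}\label{sec:wreath}

Let $C=C_p$ and let $K\ne e$ be an elementary abelian $p$-group. Put
\[
 \Lambda=\Map(K,C),\qquad \Gamma=C\wr K=\Lambda\rtimes K .
\]
We identify $C$ with the central subgroup of constant functions in $\Lambda$.
Then $G=C\times K$ is a subgroup of $\Gamma$. For a $C$-spectrum $Y$ we have
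the $\Gamma$-spectrum
\[
 Y^{\otimes K}=N_\Lambda^\Gamma(\mathrm{ev}^*Y),
\]
where $\mathrm{ev}\colon\Lambda\to C$ is evaluation at the identity. For a
$C$-space $S$ this construction takes $S_+$ to $\Map(K,S)_+$, with the usual
action of the wreath product. The double coset formula gives
\begin{equation}\label{eq:restrict}
 \Res^\Gamma_KY^{\otimes K}\simeq N_e^K\Res^C_eY,\qquad
 \Res^\Gamma_GY^{\otimes K}\simeq N_C^GY .
\end{equation}
Norms commute with inflation. So the counit $\infl_e^C(Y^C)\to Y$ induces a map
$\infl_K^\Gamma N_e^K(Y^C)\to Y^{\otimes K}$, whose adjoint is a natural map of
$K$-spectra
\[
 \alpha_Y\colon N_e^K(Y^C)\longrightarrow(Y^{\otimes K})^\Lambda .
\]
The next lemma is the stable form of the identity
$\Map(K,S/C)=\Map(K,S)/\Lambda$.

\begin{lemma}\label{lem:orbits}
If $Y$ is bounded below and $\Phi^CY=0$, then $\alpha_Y$ is an equivalence.
\end{lemma}

\begin{proof}
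Suspending $Y$ tensors $\alpha_Y$ with the regular representation sphere of
$K$, so we may assume that $Y$ is connective. The $C$-spectra with
$\Phi^CY=0$ form the category of $\Sph[C]$-modules, and the connective ones are
generated under sifted colimits by the finite free modules. Both sides of
$\alpha$ preserve sifted colimits. Thus we may assume that $Y$ is the dual
$S^\vee=F(S_+,\Sph)$ of a finite free $C$-set $S$.

Whenever a normal subgroup $J$ of a group $L$ acts freely on a finite $L$-set
$T$, the projection $T\to T/J$ induces an equivalence of $L/J$-spectra
\begin{equation}\label{eq:free}
 (T/J)^\vee\xrightarrow{\ \simeq\ }(T^\vee)^J .
\end{equation}
To see this, it suffices by restriction to consider $L/J$-fixed points, and we
can take $T=L/H$ with $H\cap J=e$. The map is then
$\Sph^{HJ/J}\to\Sph^H$, which is inflation along an isomorphism.

By \eqref{eq:free} for $S$, the counit of $Y=S^\vee$ is dual to $S\to S/C$. The
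symmetric monoidal functor $(-)^{\otimes K}$ takes it to the dual of
$\Map(K,S)\to\Map(K,S)/\Lambda$. Hence $\alpha_Y$ is the map \eqref{eq:free}
for the $\Gamma$-set $\Map(K,S)$, on which $\Lambda$ acts freely.
\end{proof}

Now fix a bounded-below spectrum $X$ and consider the bounded-below
$\Gamma$-spectrum
\[
 Z=(EC_+\otimes N_e^CX)^{\otimes K}
  \simeq\Map(K,EC)_+\otimes(N_e^CX)^{\otimes K}.
\]
From here on, Weyl groups are formed in $\Gamma$.

\begin{prop}\label{prop:wreath}
\leavevmode
\begin{enumerate}
\item[(a)] There is a cofiber sequence $\Psi^GZ\to D_G(X)\to D_K(X)$.
\item[(b)] The spectrum $D_K\bigl((X^{\otimes p})_{hC}\bigr)$ has a finite
filtration in which all layers vanish, except possibly for the two layers
\[
 (\Psi^GZ)^{hW_G}\qquad\text{and}\qquad D_K(X^{\otimes p})^{hW_K}.
\]
\end{enumerate}
\end{prop}

\begin{proof}
As a $G$-space, $\Map(K,EC)$ is coinduced from the $C$-space $EC$, so it is a
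model for $E\Ff[C]$. By \eqref{eq:restrict} we get
$\Res^\Gamma_GZ\simeq E\Ff[C]_+\otimes\NormG X$. Now (a) follows from
\eqref{eq:quotient} and \eqref{eq:norm}.

For (b), Lemma~\ref{lem:orbits} and the Adams isomorphism give
$Z^\Lambda\simeq N_e^K\bigl((X^{\otimes p})_{hC}\bigr)$. Let $\Ff$ be the family
of subgroups of $\Gamma$ which do not surject onto $K$. Then $\tE\Ff$ is the
inflation of the $K$-space $\tE\Pp$, and so
\[
 D_K\bigl((X^{\otimes p})_{hC}\bigr)\simeq\Psi^K(Z^\Lambda)
 \simeq F(\tE\Ff,Z)^\Gamma .
\]
By Lemma~\ref{lem:filtration}(b), this has a filtration with one layer
$(\Psi^LZ)^{hW_L}$ for each conjugacy class of subgroups $L\le\Gamma$ that
surject onto $K$.

Suppose that $L$ is not elementary abelian. Its Frattini subgroup $J$ is then
non-trivial, and it lies in $\Lambda$ because $K$ is elementary abelian. Since
$\Lambda$ acts freely on $\Map(K,EC)$, the $L/J$-spectrum $\Phi^JZ$ is zero.
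Hence $\Psi^LZ=0$ by Proposition~\ref{prop:frattini}.

Suppose that $L$ is elementary abelian. Then $L\to K$ splits. By Shapiro's
lemma $H^1(K;\Lambda)=0$, so all complements to $\Lambda$ in $\Gamma$ are
conjugate, and we may assume that $K\le L$. As $L$ is abelian,
$L\cap\Lambda$ lies in $\Lambda^K=C$. Thus $L=K$ or $L=G$. Finally,
$\Psi^KZ\simeq D_K(X^{\otimes p})$ by \eqref{eq:restrict}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:vanishing}]
We use induction on $|G|$. By Proposition~\ref{prop:frattini} we may assume
that $G$ is elementary abelian. By Corollary~\ref{cor:vector} it suffices to
show that $D_G(X)=0$ when $X$ is an $\Fp$-vector space. For $G=C_p$ this is
Corollary~\ref{cor:cyclic}. Otherwise write $G=C\times K$ with $K\ne e$, and let
$Z$ be as above.

By induction, $p$ acts invertibly on the values of $D_K$ at the bounded-below
spectra $X$, $X^{\otimes p}$ and $(X^{\otimes p})_{hC}$. Since $p$ is zero on
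$X$, we get $D_K(X)=0$. Proposition~\ref{prop:wreath} now shows that
$D_G(X)\simeq\Psi^GZ$, and that $p$ acts invertibly on $(\Psi^GZ)^{hW_G}$.

The $\Gamma$-spectrum $Z$ is a module over $(N_e^C\Fp)^{\otimes K}$. The
geometric $G$-fixed points of this algebra are $\Phi^G\NormG\Fp\simeq\Fp$. This
ring is discrete and has no non-trivial automorphisms, so $W_G$ acts trivially
on it. By \eqref{eq:module}, $\Psi^GZ$ is thus a module spectrum over the group
algebra $\Fp[W_G]$, and
\[
 \map_{\Fp[W_G]}(\Fp,\Psi^GZ)\simeq(\Psi^GZ)^{hW_G}=0,
\]
because this is an $\Fp$-module on which $p$ is invertible. As $W_G$ is a
$p$-group, the module $\Fp[W_G]$ has a finite filtration whose quotients are
all the trivial module $\Fp$. Therefore
\[
 D_G(X)\simeq\Psi^GZ\simeq\map_{\Fp[W_G]}(\Fp[W_G],\Psi^GZ)=0. \qedhere
\]
\end{proof}

By Proposition~\ref{prop:reduction}, this also proves
Theorems~\ref{thm:tate} and~\ref{thm:main}.

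\begin{thebibliography}{99}

\bibitem{AGM}
J.~F. Adams, J.~H. Gunawardena and H.~Miller,
\emph{The Segal conjecture for elementary abelian $p$-groups},
Topology 24 (1985), 435--460.

\bibitem{ABGHLM}
V.~Angeltveit, A.~J. Blumberg, T.~Gerhardt, M.~A. Hill, T.~Lawson and
M.~A. Mandell, \emph{Topological cyclic homology via the norm},
Doc. Math. 23 (2018), 2101--2163.

\bibitem{BH}
T.~Bachmann and M.~Hoyois, \emph{Norms in motivic homotopy theory},
Ast\'erisque 425 (2021).

\bibitem{BR}
H.~S. Bergsaker and J.~Rognes, \emph{The Segal conjecture for smash powers},
J. Topol. 16 (2023), 567--587.

\bibitem{Boa}
J.~M. Boardman, \emph{Conditionally convergent spectral sequences},
Contemp. Math. 239 (1999), 49--84.

\bibitem{Car}
G.~Carlsson, \emph{Equivariant stable homotopy and Segal's Burnside ring
conjecture}, Ann. of Math. 120 (1984), 189--224.

\bibitem{CMP}
J.~Caruso, J.~P. May and S.~B. Priddy,
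\emph{The Segal conjecture for elementary abelian $p$-groups II},
Topology 26 (1987), 413--433.

\bibitem{EKMM}
A.~D. Elmendorf, I.~Kriz, M.~A. Mandell and J.~P. May,
\emph{Rings, modules, and algebras in stable homotopy theory},
Math. Surveys Monogr. 47, Amer. Math. Soc., 1997.

\bibitem{Gun}
J.~H. Gunawardena, \emph{Segal's conjecture for cyclic groups of (odd) prime
order}, J.~T. Knight Prize Essay, Cambridge, 1980.

\bibitem{HM}
L.~Hesselholt and I.~Madsen, \emph{On the $K$-theory of finite algebras over
Witt vectors of perfect fields}, Topology 36 (1997), 29--101.

\bibitem{HHR}
M.~A. Hill, M.~J. Hopkins and D.~C. Ravenel,
\emph{On the nonexistence of elements of Kervaire invariant one},
Ann. of Math. 184 (2016), 1--262.

\bibitem{Lin}
W.~H. Lin, \emph{On conjectures of Mahowald, Segal and Sullivan},
Math. Proc. Cambridge Philos. Soc. 87 (1980), 449--458.

\bibitem{LM}
A.~Lindenstrauss and R.~McCarthy,
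\emph{On the Taylor tower of relative $K$-theory},
Geom. Topol. 16 (2012), 685--750.

\bibitem{LNR}
S.~Lun\o e-Nielsen and J.~Rognes, \emph{The topological Singer construction},
Doc. Math. 17 (2012), 861--909.

\bibitem{MM}
J.~P. May and J.~E. McClure, \emph{A reduction of the Segal conjecture},
Current trends in algebraic topology, Part 2, CMS Conf. Proc. 2 (1982),
209--222.

\bibitem{Mil}
J.~Milnor, \emph{The Steenrod algebra and its dual},
Ann. of Math. 67 (1958), 150--171.

\bibitem{NikICM}
T.~Nikolaus, \emph{Frobenius homomorphisms in higher algebra},
Proceedings of the International Congress of Mathematicians 2022.

\bibitem{NikCp}
T.~Nikolaus, \emph{A short proof of the Segal conjecture for $C_p$},
arXiv:2610.39440.

\bibitem{Nik}
T.~Nikolaus, \emph{The generalized Segal conjecture and the coalgebraic
Frobenius}, arXiv:2611.33372.

\bibitem{NS}
T.~Nikolaus and P.~Scholze, \emph{On topological cyclic homology},
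Acta Math. 221 (2018), 203--409.

\bibitem{PW}
S.~Priddy and C.~Wilkerson, \emph{Hilbert's Theorem 90 and the Segal
conjecture for elementary abelian $p$-groups},
Amer. J. Math. 107 (1985), 775--785.

\bibitem{QV}
D.~Quillen and B.~B. Venkov, \emph{Cohomology of finite groups and elementary
abelian subgroups}, Topology 11 (1972), 317--318.

\bibitem{Sub}
V.~Subramanian, \emph{The Segal conjecture for large objects and semiadditive
lifts}, arXiv:2610.40209.

\end{thebibliography}

\end{document}
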